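\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\emph{\roman{enumi})}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
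\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rationality of discrete series zeta functions]{Rationality of discrete series zeta functions of semisimple $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 20E18, 20E42, 22E35, 11M41}

\begin{abstract}
Let $G$ be a semisimple group over a finite extension of $\Q_p$. We prove that the Dirichlet series which enumerates the discrete series of $G$ by formal degree is virtually rational in $p^{-s}$. There is no hypothesis on $p$ or on ramification, so the theorem covers groups whose discrete series have not been classified. The zeta function vanishes at $s=-2$. If $G$ is almost simple with Coxeter number $h$, its abscissa of convergence is $2/h$. The proof identifies the discrete series with unit vectors in lattices of bounded rank, built from characters of compact open subgroups, and shows that these lattices vary definably.
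\end{abstract}

\maketitle

\section{Introduction}

If a compact group $K$ has finitely many irreducible characters of each degree, these are enumerated by the series $\sum_{\rho\in\Irr(K)}\rho(1)^{-s}$. As in \cite{SZ}, a Dirichlet series is called \emph{virtually rational in $p^{-s}$} if it can be written as
\[
 \sum_{i=1}^k n_i^{-s}f_i(p^{-s}),\qquad n_i\in\Z_{>0},\quad f_i(t)\in\Q(t).
\]
Jaikin-Zapirain \cite{Ja} showed, for odd $p$, that the series of a compact $p$-adic analytic group with perfect Lie algebra is of this kind. Stasinski and Zordan \cite{SZ} found a proof valid for every $p$. These theorems count representations without classifying them. We prove a theorem of the same nature for non-compact groups.

Throughout, $F$ is a finite extension of $\Q_p$ with residue field of order $q$, and $G$ is the group of $F$-points of a non-trivial connected semisimple $F$-group. Representations are smooth and complex. An irreducible representation $\pi$ of $G$ is a \emph{discrete series} if its matrix coefficients are square integrable. Its \emph{formal degree} $d(\pi)$ is defined by $\int_G|\langle\pi(g)v,v\rangle|^2\,dg=d(\pi)^{-1}$ for unit vectors $v$. Put
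\[
 Z_G(s)=\sum_{\pi}d(\pi)^{-s},
\]
the sum being over the discrete series. If $G$ is compact of volume one, this is the series above. According to the conjecture of Hiraga, Ichino and Ikeda \cite{HII}, $Z_G(s)$ is a weighted count of discrete Langlands parameters by their adjoint gamma factors.

For anisotropic $G$, virtual rationality of $Z_G(s)$ is a case of \cite{Ja,SZ}, and the Jacquet--Langlands correspondence transfers it to $\mathrm{PGL}_n(F)$. If $G$ is tamely ramified and $p$ does not divide the order of the Weyl group, the supercuspidal representations are known by work of Yu, Kim and Fintzen \cite{Yu,Ki,Fi}, and their formal degrees were computed by Schwein \cite{Sc}. For general $G$ and small $p$ there is no classification even of the supercuspidal representations, and new ones are still being constructed \cite{FS,Fa}.

\subsection{Main result and consequences}

\begin{thm}\label{thm:main}
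For a suitable Haar measure on $G$, all formal degrees are integers, each integer occurs finitely often, and $Z_G(s)$ is virtually rational in $p^{-s}$.
\end{thm}

Write $\zeta_G(s)$ for the function defined by $Z_G(s)$.

\begin{thm}\label{thm:cons}
The function $\zeta_G(s)$ has the following properties.
\begin{enumerate}
\item It is meromorphic on $\C$ and has rational abscissa of convergence.
\item It is regular at the negative integers, and $\zeta_G(-2)=0$.
\item If $G$ is almost simple and $h$ is the Coxeter number of a component of its absolute root system, then the abscissa is $2/h$.
\end{enumerate}
\end{thm}

Part \emph{ii)} is the analogue of a theorem of Gonz\'alez-S\'anchez, Jaikin-Zapirain and Klopsch \cite{GJK} on compact groups. Larsen and Lubotzky \cite{LL} obtained the abscissa $2/h$ for compact simple Lie groups and for $\mathrm{SL}_1(D)$, where $D$ is a $p$-adic division algebra. They also showed that compact open subgroups of isotropic groups have abscissa at least $1/15$, however large $h$ is. By \emph{iii)}, the value $2/h$ reappears when one counts the representations of the isotropic group itself.

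\subsection{Outline of the paper and the proofs}
Sections~\ref{sec:model} and~\ref{sec:prelim} contain background. The proof then has three steps.

In Section~\ref{sec:poly} we single out the \emph{polystable} characters of Moy--Prasad groups. They are defined in terms of fixed vectors of unipotent subgroups, with no use of Lie algebras. Every non-zero representation of $G$ contains one, and those which intertwine with a given one lie, up to conjugacy, along a single affine subspace of the building. Improving a character by moving the point in the building is a familiar method \cite{MP,Ki,Fi}, and Reeder and Yu \cite{RY} used stability to control intertwining. A convexity property lets us apply these ideas at all levels of the filtration. The geometry is that of Serre's complete reducibility \cite{Se}.

In Section~\ref{sec:reduction} we use polystable characters to build projective resolutions, modelled on those of Schneider and Stuhler \cite{SS} and Meyer and Solleveld \cite{MS}; cancellations similar to ours occur in \cite{BKV}. The point is that our resolution of an irreducible representation involves a \emph{bounded} number of characters of compact subgroups. We deduce a bijection between the discrete series and certain unit vectors in explicit lattices of bounded rank (Theorem~\ref{thm:unit}). This expresses $Z_G(s)$ through finitely many partial zeta series.

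In Section~\ref{sec:rat} we prove that these are virtually rational. As in \cite{HMR,SZ}, we code characters by linear characters of open subgroups and apply a theorem of Cluckers. We need restriction multiplicities to be definable for groups that are not pro-$p$, and for this we prove a bounded form of Brauer's induction theorem. Theorem~\ref{thm:cons} is proved in Section~\ref{sec:values}.

\subsection{Remarks on the positive characteristic case}
Sections~\ref{sec:prelim} and~\ref{sec:poly} and Proposition~\ref{prop:res} hold over every non-archimedean local field. The model theory needs characteristic zero. We do not settle rationality over $\mathbb{F}_q(\!(t)\!)$, which is asked about for compact groups in \cite[Problem~6.2]{LL} and in \cite{SZ}.

\section{Basics from model theory}\label{sec:model}

\emph{Definable} will mean definable in the valued field $\Q_p$ with restricted analytic functions; see \cite[Section~2]{SZ}. The following result is due to Cluckers \cite[Theorem~A.2]{HMR}, in the form stated in \cite{SZ}.

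\begin{thm}\label{thm:cluckers}
Let $(X_n)_{n\ge0}$ be a definable family of subsets of $\Q_p^k$, with a definable family of equivalence relations. If $X_n$ has a finite number $a_n$ of classes for every $n$, then $\sum a_nt^n$ is rational. Its denominator is a product of factors $1-p^it^j$ with $i\in\Z$ and $j>0$.
\end{thm}

A compact $p$-adic analytic group $K$ is a definable group by means of finitely many charts. Continuous homomorphisms between such groups are locally analytic, hence definable. A \emph{linear pair} $(H,\chi)$ in $K$ consists of an open subgroup $H$ and a character $\chi$ of $H$ of degree one.

\begin{lem}\label{lem:pairs}
The linear pairs in $K$ are parametrised, with repetitions, by a definable set. The relations $g\in H$ and $\chi(g)=\chi'(g')$ are definable in the parameters. For fixed $c$, so is the relation $|K:H|=cp^n$, with $n$ as a variable.
\end{lem}

\begin{proof}
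This is the coding of \cite[Section~6]{SZ}. Let $N$ be an open normal uniform subgroup, of dimension $d$. By \cite[Sections~1--2]{dS}, the map $(g,\lambda)\mapsto g^\lambda$ on $N\times\Z_p$ is definable, and $H\cap N$ has a good basis $h_1,\dots,h_d$, so that its elements are the products $h_1^{\lambda_1}\cdots h_d^{\lambda_d}$. Good bases form a definable set on which $\log_p|N:H\cap N|$ is definable. We may view $\chi$ as taking values in $\Z/m\times\Q_p/\Z_p$, where $m$ is the prime-to-$p$ part of $|K:N|$. Code $(H,\chi)$ by a good basis, a transversal for $H\cap N$ in $H$, and the values of $\chi$ on these elements. It is a first order condition that such data define a subgroup and a homomorphism on it.
\end{proof}

\section{Preliminaries on buildings and Iwahori factorisations}\label{sec:prelim}

\subsection{Moy--Prasad groups}
Let $\cB$ be the Bruhat--Tits building of $G$, and $G_x$ the stabiliser of $x\in\cB$, a compact open subgroup. A maximal split torus $S$ has an apartment $\cA(S)$, which is an affine space under $V(S)=X_*(S)\otimes\R$. A vector $\nu\in V(S)$ defines a parabolic subgroup $P_\nu=M_\nu N_\nu$, where $N_\nu$ contains the root groups with $a(\nu)>0$. When $\nu$ is understood we write $P=MN$, and $\bar P=M\bar N$ for $P_{-\nu}$. Put $\fa_M=\{\nu\mid M\subseteq M_\nu\}$.

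A Levi subgroup $M$ is \emph{at $x$} if it contains some $S$ with $x\in\cA(S)$. The affine space $x+\fa_M$ does not depend on $S$, and the centre of $M$ acts cocompactly on it. The letter $\eps$ always denotes a sufficiently small positive number.

Let $G_{x,r}$, for $r\ge0$, be the Moy--Prasad groups. Put $G_{x,r+}=G_{x,r+\eps}$, $U_x=G_{x,0+}$, and $H_{x,r}=H\cap G_{x,r}$ for $H\le G$. We use the following standard facts \cite{MP}, \cite[Chapters~7 and~13]{KP}, in which $x\in\cA(S)$ and $\nu\in V(S)$.

\begin{itemize}
\item[(B1)] The groups $G_{x,r}$ are open and normal in $G_x$. They are generated by the $r$-th term of a filtration of the centraliser of $S$ and by the affine root groups $X_\psi$ with $\psi(x)\ge r$. The jumps of that filtration, and the constant terms of the $\psi$ for a suitable origin, are rational with bounded denominators. Also $[U_x,G_{x,r}]\subseteq G_{x,r+}$.
\item[(B2)] For $r>0$ we have $G_{x,r}=\bar N_{x,r}M_{x,r}N_{x,r}$. For $r\geq 0$, the group $N_{x,r}$ is the product of its intersections with the root groups, in any order. If $y=x+\nu$ and $r\ge0$, then
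\[
 M_{y,r}=M_{x,r},\qquad N_{x,r}\subseteq N_{y,r+},\qquad \bar N_{y,r}\subseteq\bar N_{x,r+}.
\]
\item[(B3)] If $z=x+\eps\nu$ and $r\ge0$, then
\[
 G_{z,r}=\bar N_{x,r+}M_{x,r}N_{x,r},\qquad G_{z,r+}=\bar N_{x,r+}M_{x,r+}N_{x,r}.
\]
\item[(B4)] For $y\in\cA(S)$, the $X_\psi$ with $\psi(x),\psi(y)\ge0$ generate a group which is transitive on the apartments containing $x$ and $y$. Every parabolic subgroup, with unipotent radical $N$ say, has a Levi factor at $x$, unique up to conjugation by $N_{x,0}$.
\end{itemize}

Let $T_x$ be the tangent cone of $\cB$ at $x$. It is a CAT(0) space and a finite union of \emph{apartments} $V(S)$ with $x\in\cA(S)$. Any two points lie in a common apartment. They are \emph{opposite} if they are negatives of each other there. By (B3) and (B4), a point $\nu\in T_x$ determines $P_\nu$ up to conjugation by $U_x$, and the \emph{face} $C(\nu)=\{\eta\in V(S)\mid P_\eta\supseteq P_\nu\}$ lies in every apartment containing $\nu$.

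\subsection{Split characters}
Call an open subgroup $J$ of $U_x$ \emph{decomposed}, with respect to $S$, if $J=(J\cap\bar N)(J\cap M)(J\cap N)$ for every $\nu\in V(S)$. We use the same language inside Levi subgroups. For a representation $\theta$ of $J$, write $\theta^N$ for the space of $(J\cap N)$-fixed vectors, a representation of $J\cap M$. Two observations will be used often. Let $\theta$ be irreducible.
\begin{itemize}
\item[(O1)] If $W\subseteq\theta^N$ is non-zero and $(J\cap M)$-stable, then $\theta$ is spanned by $(J\cap\bar N)W$. This follows from the factorisation.
\item[(O2)] If $u\in N$ normalises $J$, then $({}^u\theta)^N\cong\theta^N$. Indeed, $u^{-1}mu\in m(J\cap N)$ for $m\in J\cap M$.
\end{itemize}
The next lemma is essentially due to Dat \cite{Da} and to Crisp, Meir and Onn \cite{CMO}.

\begin{lem}\label{lem:split}
Let $J$ be decomposed and $\theta\in\Irr(J)$.
\begin{enumerate}
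\item If $\theta^N$ and $\theta^{\bar N}$ are non-zero, they are irreducible and isomorphic. The condition and the isomorphism class depend only on $M$. We say that $M$ \emph{splits} $\theta$, and write $\theta_M$ for the class.
\item The map $\theta\mapsto\theta_M$ is a bijection from the characters split by $M$ to $\Irr(J\cap M)$. Its inverse $i_J$ satisfies $i_J=i_J\circ i_{J\cap L}$ for Levi subgroups $L\supseteq M$.
\item If $J'\subseteq J$ is decomposed and $\sigma\in\Irr(J\cap M)$ contains $\sigma'\in\Irr(J'\cap M)$, then $i_J(\sigma)$ contains $i_{J'}(\sigma')$.
\end{enumerate}
\end{lem}

\begin{proof}
By (O1), averaging over $J\cap\bar N$ maps every non-zero subrepresentation of $\theta^N$ onto $\theta^{\bar N}$. With the symmetric statement, this gives the first claim. Let $P'=MN'$ be adjacent to $P$, and let $LN''$ be the parabolic subgroup they generate, with $L\supseteq M$. Then $\theta^{N''}\cong\theta^{\bar N''}$ and $N'=N''(\bar N\cap L)$. Hence $\theta^{N'}\cong\theta^{\bar N}$, and likewise $\theta^{\bar N'}\cong\theta^N$. This proves \emph{i)}.

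For \emph{ii)}, divide by a small group $G_{x,r}$ to make $J$ finite. By Mackey's formula, $\Hom_J(\Ind_{J\cap P}^J\sigma,\Ind_{J\cap\bar P}^J\sigma)$ has dimension one, so the two induced representations have exactly one common constituent. Transitivity follows by taking fixed vectors in stages.

For \emph{iii)}, let $W\subseteq i_J(\sigma)^N$ afford $\sigma'$. Its average over $J\cap\bar N$ is non-zero, hence so is its average over $J'\cap\bar N$. Thus the $J'$-span of $W$ has a constituent with $(J'\cap\bar N)$-fixed vectors. This constituent must be $i_{J'}(\sigma')$.
\end{proof}

If $J$ is a Moy--Prasad group at $y$, we write $i_y$ for $i_J$.

\begin{lem}\label{lem:normal}
Let $J\lhd U$ be decomposed groups and $\rho\in\Irr(U)$. Suppose that $\rho^{J\cap N}$ and $\rho^{J\cap\bar N}$ are non-zero. Then these representations of $J\cap M$ have the same constituents, which form one orbit under $U\cap M$. For each constituent $\sigma$, the representation $\rho$ contains $i_J(\sigma)$.
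\end{lem}

\begin{proof}
Let $\sigma\subseteq\theta^N$ and $\sigma'\subseteq\theta'^{\bar N}$ be irreducible, where $\theta,\theta'$ are constituents of $\rho|_J$. By Clifford's theorem $\theta'={}^{\bar umu}\theta$, with $\bar u$, $m$, $u$ in the three factors of $U$. By (O2), the constituent ${}^{mu}\theta={}^{\bar u^{-1}}\theta'$ contains ${}^m\sigma$ among its $N$-fixed vectors and $\sigma'$ among its $\bar N$-fixed vectors. It is therefore $i_J(\sigma')$, and $\sigma'={}^m\sigma$.
\end{proof}

\section{Polystable characters}\label{sec:poly}

\begin{defn}
Let $r>0$ and $\theta\in\Irr(G_{x,r})$. Let $\cP(\theta)$ be the set of parabolic subgroups of $G$ whose unipotent radical $N$ satisfies $\theta^N\ne0$. A \emph{support} of $\theta$ is a Levi subgroup $M$ at $x$ which splits $\theta$, such that $\theta_M^{N'}=0$ for the unipotent radical $N'$ of every proper parabolic subgroup of $M$. We call $\theta$ \emph{polystable} if, for every $s\ge r$, the constituents of $\theta|_{G_{x,s}}$ have a support.
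\end{defn}

The constituents are conjugate, so it suffices to test one of them for each $s$. Trivial characters are polystable.

\subsection{Complete reducibility}
A \emph{plane} in $T_x$ is a two-dimensional linear subspace of an apartment. The following is a variant of a criterion in \cite[Section~2]{Se}.

\begin{lem}\label{lem:cone}
Let $\Delta\subseteq T_x$ be a convex cone which contains $C(\lambda)$ for each $\lambda\in\Delta$. Suppose that $\fa_M\subseteq\Delta$, and that $C(\nu)$ is a maximal face of $\Delta$ whenever $\nu\in\fa_M$ and $M_\nu=M$. Then:
\begin{enumerate}
\item every $\mu\in\Delta$ has an opposite in $\fa_M$;
\item any two linearly independent $\nu,\mu\in\Delta$ lie in a plane contained in $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{i)} Define $\langle\mu,\eta\rangle$ using a common apartment. By the CAT(0) inequality, it is a concave function of $\eta\in\fa_M$. Let $\eta_0$ minimise $\varphi(\eta)=|\eta|^2+2\langle\mu,\eta\rangle$ on $\fa_M$. The directional derivatives of $\varphi$ at $\eta_0$ are non-negative. By concavity, those in two opposite directions have non-positive sum. Hence they all vanish.

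Choose $\nu\in\fa_M$ with $M_\nu=M$ and $\eta_0\in C(\nu)$, and work in an apartment containing $\nu$ and $\mu$. Since $\nu+\eps\mu\in\Delta$, maximality puts $\mu$ in the span of $C(\nu)$. On $C(\nu)$ we have $\varphi(\eta)=|\eta+\mu|^2-|\mu|^2$, so $\eta_0+\mu$ is orthogonal to this span. Thus $\eta_0=-\mu$.

\emph{ii)} Take $\lambda\in(\nu,\mu]$ close to $\nu$, so that $\nu\in C(\lambda)$. An opposite of $\lambda$ in $\Delta$ and the face $C(\lambda)$ generate a convex cone which is a linear space. So some plane $\Pi\subseteq\Delta$ contains a non-trivial initial piece of $[\nu,\mu]$. There are finitely many such planes. Choose one for which the piece, now called $[\nu,\lambda]$, is longest, and suppose $\lambda\ne\mu$.

Take $\lambda'\in(\lambda,\mu]$ with $\lambda\in C(\lambda')$, and then put $\xi=-\lambda+\eps\nu\in\Pi$. An apartment containing $\lambda'$ and $\xi$ contains $\lambda$. It therefore contains the sector of $\Pi$ between $\lambda$ and $\xi$, and in particular $\nu$. In this apartment $\lambda'=(1+\delta)\lambda-\delta\nu$ with $\delta>0$. For $\eps<\delta/(1+\delta)$, the convex cone generated by $\nu,\xi,\lambda'$ is a plane. It lies in $\Delta$ and contains $[\nu,\lambda']$, a contradiction.
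\end{proof}

\begin{prop}\label{prop:cr}
Let $\theta\in\Irr(G_{x,r})$ be polystable, with support $M$.
\begin{enumerate}
\item Every $P\in\cP(\theta)$ has a Levi factor at $x$ which splits $\theta$.
\item Every Levi subgroup at $x$ which splits $\theta$ contains ${}^\gamma M$, for some $\gamma\in G_{x,0}$ fixing $\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\rho\in\Irr(U_x)$ above $\theta$. For $s\ge r$ put
\[
 \Delta_s=\{\nu\in T_x\mid\rho^{N_\nu\cap G_{x,s}}\ne0\}.
\]
We show, by downward induction over the jumps, that Lemma~\ref{lem:cone} applies to $\Delta_s$ and to any support $M_s$ of a constituent of $\rho|_{G_{x,s}}$. Clearly $\Delta_s$ is a cone containing the faces of its points. It contains $\fa_{M_s}$ by Lemma~\ref{lem:split}. If $M_\nu=M_s$, then all constituents of $\rho^{N_\nu\cap G_{x,s}}$ are conjugate, by Lemma~\ref{lem:normal}. By the definition of a support, none has fixed vectors for the radical of a proper parabolic subgroup of $M_s$. This gives the maximality. It remains to prove convexity, which is clear for large $s$, when $\Delta_s=T_x$.

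Let $\nu,\mu\in\Delta_s$. We may assume that they are linearly independent. By induction they lie in a plane $\Pi\subseteq\Delta_{s+}$, say $\Pi\subseteq V(S)$. For $\lambda\in\Pi$ put
\[
 J_\lambda=G_{x,s+}(G_{x,s}\cap N_\lambda),\qquad D_\lambda=\{\xi\in\Pi\mid\rho^{J_\lambda\cap N_\xi}\ne0\}.
\]
By (B1) and (B2), $J_\lambda$ is decomposed and normal in $U_x$. Suppose that $\pm\xi\in D_\lambda$. Since $N_{\pm\xi+\eps\eta}=N_{\pm\xi}(M_\xi\cap N_\eta)$, Lemmas~\ref{lem:normal} and~\ref{lem:split} give the following.
\begin{itemize}
\item[(a)] If $\eta\in\Pi$ and $-\xi+\eps\eta\in D_\lambda$, then $\xi+\eps\eta\in D_\lambda$.
\item[(b)] If every root vanishing on $\xi$ vanishes on $\Pi$, then $D_\lambda=\Pi$.
\end{itemize}
We have $\nu\in D_\nu$ by hypothesis. As $J_\nu\cap P_{-\nu}\subseteq G_{x,s+}$, the set $D_\nu$ also contains $-\nu$ and $-\nu\pm\eps\mu$. By (a) it contains $\nu+\eps\mu$, so $D_\nu=\Pi$ by (b). In the same way $D_\mu=\Pi$.

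Now let $\lambda\in[\nu,\mu]$ and $\xi=\mu-\nu+\eps\nu$. A root which is positive on $\lambda$ and on $\xi$ is positive on $\mu$. Hence $J_\lambda\cap N_\xi\subseteq J_\mu$, and similarly $J_\lambda\cap N_{-\xi}\subseteq J_\nu$. It follows that $\pm\xi\in D_\lambda$. By (b) we get $\lambda\in D_\lambda$, which means $\lambda\in\Delta_s$. This completes the induction.

Let $P=P_\mu\in\cP(\theta)$, with $\mu$ in an apartment of $T_x$. Then $\mu\in\Delta_r$ has an opposite $\eta\in\fa_M$, and $P'=P_\eta\supseteq M$ belongs to $\cP(\theta)$. Some $U_x$-conjugate $\bar P$ of $P'$ is opposite to $P$, with $P\cap\bar P$ at $x$. By (B2), $P'$ is conjugate to $\bar P$ under $U_x\cap P$. So $P'$ is itself opposite to $P$, and $P\cap P'$ is a Levi subgroup at $x$ which splits $\theta$. This proves \emph{i)}.

If two Levi factors at $x$ of one parabolic subgroup split $\theta$, then the element of $N_{x,0}$ conjugating one to the other fixes $\theta$, by (O2) and Lemma~\ref{lem:split}. Given $L$ as in \emph{ii)}, choose $P$ with Levi factor $L$. Apply this remark to $L$ and $P\cap P'$, and then to $P\cap P'$ and $M_\eta\supseteq M$.
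\end{proof}

\begin{lem}\label{lem:move}
Suppose that $L$ splits the polystable character $\theta\in\Irr(G_{x,r})$, and let $y\in x+\fa_L$. Then $i_y(\theta_L)\in\Irr(G_{y,r})$ is polystable.
\end{lem}

\begin{proof}
Let $s\ge r$ and let $\sigma$ be a constituent of $\theta_L|_{L_{x,s}}$. Then $i_x(\sigma)$ occurs in $\theta$, so by Proposition~\ref{prop:cr} it has a support $M\subseteq L$. By transitivity, $M$ is a support of $i_y(\sigma)$, which occurs in $i_y(\theta_L)$.
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop:exist}
Every non-zero representation $V$ of $G$ contains a polystable character of $U_y$, for some $y\in\cB$.
\end{prop}

\begin{proof}
Consider the polystable characters of groups $G_{x,r+}$, $r\ge0$, which occur in $V$. There are some, because $V$ is smooth. Choose one, $i_x(\sigma)$, with a support $M$ of the largest possible dimension. Call $t\in[0,r]$ \emph{attained} if $V$ contains $i_y(\tau)$ for some $y\in x+\fa_M$ and some $\tau\in\Irr(M_{x,t+})$ above $\sigma$. Such an $i_y(\tau)$ is polystable with support $M$. Indeed, Lemma~\ref{lem:move} deals with the levels above $r$, and $M$ is a support at the remaining levels.

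Let $t$ be the infimum of the attained numbers, and take data $(t_n,y_n,\tau_n)$ with $t_n\to t$. Conjugating by central elements of $M$ and passing to a subsequence, we may assume $y_n\to y$. For large $n$ we have $G_{y,t+}\subseteq G_{y_n,t_n+}$ and $M_{x,t+}=M_{x,t_n+}$. By Lemma~\ref{lem:split}\,\emph{iii)}, $t$ is attained, say by $\theta=i_y(\tau)$. We must show that $t=0$.

Suppose $t>0$. Choose $\rho\in\Irr(G_{y,t})$ in $V$ above $\theta$, and a minimal element $P$ of $\cP(\rho)$. After conjugating $P$ by $G_{y,t}$ we have $P\in\cP(\theta)$. By Proposition~\ref{prop:cr}, after conjugating $\rho$ and $P$ by an element fixing $\theta$, we may assume that $P=P_\nu=LN$ with $L\supseteq M$.

Put $z=y+\eps\nu$. By (B3), $J=G_{z,t}$ is normal in $G_{y,t}$, and $\rho^{J\cap N}\ne0$, while $\rho^{J\cap\bar N}$ contains $\theta_L$. Lemma~\ref{lem:normal} gives $\tau'\in\Irr(L_{y,t})$ above $\theta_L$ such that $\rho$ contains $i_z(\tau')$. By the minimality of $P$, the group $L$ is a support of $i_z(\tau')$. As $i_z(\tau')$ lies above $i_z(\theta_L)$, it is polystable by Lemma~\ref{lem:move}. The choice of $M$ forces $L=M$. But $G_{z,t}=G_{z,t'+}$ for some $t'<t$, so $t'$ is attained. This is a contradiction.
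\end{proof}

\subsection{Intertwining}
Characters $\theta\in\Irr(G_{x,r})$ and $\theta'\in\Irr(G_{y,r})$ are \emph{linked} if they have a common constituent on $G_{x,r}\cap G_{y,r}$.

\begin{prop}\label{prop:link}
Let $\theta$ and $\theta'$ be polystable and linked. Then $x$ and $y$ lie in an apartment for which $L=M_{y-x}$ splits both characters, and $\theta'=i_y(\theta_L)$.
\end{prop}

\begin{proof}
Let $\phi\colon\theta'\to\theta$ be a non-zero $(G_{x,r}\cap G_{y,r})$-map. Given an apartment containing $x$ and $y$, write $P_{y-x}=P=LN$. By (B2), $\phi$ is equivariant for $\bar N_{y,r}$, $L_{x,r}$ and $N_{x,r}$. If $\theta'^N\ne0$, then (O1) shows that $\phi(\theta'^N)$ is a non-zero subspace of $\theta^N$. Using also the adjoint of $\phi$, we obtain
\begin{equation}\label{eq:transfer}
 P\in\cP(\theta')\Longrightarrow P\in\cP(\theta),\qquad \bar P\in\cP(\theta)\Longrightarrow\bar P\in\cP(\theta').
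\end{equation}

We use downward induction over the jumps at $x$ and $y$, the case of trivial characters being clear. Choose an irreducible $G_{y,r+}$-subspace $W\subseteq\theta'$ with $\phi(W)\ne0$. It is linked to a constituent of $\theta|_{G_{x,r+}}$, so by induction we can choose the apartment so that $L$ splits $W$. By (O1), $\phi(W^{N_{y,r+}})\ne0$. Since $N_{x,r}\subseteq N_{y,r+}$, it follows that $P\in\cP(\theta)$.

By Proposition~\ref{prop:cr} and (B4), we can move the apartment by an element of $N_{x,0}$, which fixes $x$ and $y$, so that $\bar P\in\cP(\theta)$. Then $\bar P\in\cP(\theta')$ by \eqref{eq:transfer}. Next move it by an element of $\bar N_{y,0}$, which fixes $x$, $y$ and $\bar P$, so that $P\in\cP(\theta')$. Then $P\in\cP(\theta)$ by \eqref{eq:transfer}. So $L$ splits both characters, and $\phi$ induces an isomorphism $\theta'_L\cong\theta_L$.
\end{proof}

\section{Reduction to the partial zeta series}\label{sec:reduction}

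\subsection{A small resolution}
Cut each apartment by the \emph{walls} $\psi=\psi'$, where $\psi$ and $\psi'$ have different gradients and each is an affine root, zero, or a jump of the filtration in (B1). This gives a $G$-invariant, locally finite decomposition of $\cB$ into relatively open bounded polytopes, which we call \emph{cells}. Points of one cell have the same chain of Moy--Prasad groups and lie in the same apartments. So they have the same group $U_x$ and the same polystable characters of it.

In any representation of a group containing $U_x$, let $E_x$ be the projection onto the sum of the polystable isotypic components for $U_x$. It depends only on the cell $\sigma$ of $x$, and we also denote it by $E_\sigma$.

\begin{lem}\label{lem:local}
Let $W$ be a representation of $G_y$.
\begin{enumerate}
\item If $z=y+\eps\nu$, then $(E_yW)^{N_\nu\cap G_{y,0}}\subseteq E_zW\subseteq E_yW$.
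\item Let $\theta\in\Irr(U_x)$ be polystable, $x\ne y$, and $z=y+\eps(x-y)$. Then every $(U_x\cap G_y)$-map $\phi\colon\theta\to E_yW$ has image in $E_zW$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{i)} By (B3), $U_z=U_yN_{y,0}$. Let $\eta$ be a constituent of the $U_z$-span of $(E_yW)^{N_{y,0}}$. Then $\eta^N\ne0$, so $\eta$ contains a polystable $\theta\in\Irr(U_y)$ with $P_\nu\in\cP(\theta)$. After moving the apartment by $N_{y,0}$, we may assume that $M=M_\nu$ splits $\theta$. As $\bar N_{z,0+}=\bar N_{y,0+}$, we get $\eta=i_z(\theta_M)$. This is polystable by Lemma~\ref{lem:move}.

Now let $\eta\in\Irr(U_z)$ be polystable. It is also polystable at $z'=y+\tfrac12\eps\nu$, which is in the same cell. Proposition~\ref{prop:link}, applied to $\eta$ at $z$ and at $z'$, gives an apartment containing the closure of this cell in which $M=M_\nu$ splits $\eta$. Then $\eta$ contains the polystable character $i_y(\eta_M)$, and all constituents of $\eta|_{U_y}$ are conjugate to it.

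\emph{ii)} Assume $\phi\ne0$. By Proposition~\ref{prop:link} we can choose an apartment in which $M_{y-x}$ splits $\theta$. Put $N=N_{y-x}$. The space $\phi(\theta^{\bar N})$ is fixed by $\bar N_{y,0}\subseteq\bar N_{x,0+}$, so it lies in $E_zW$ by \emph{i)}. By (O1), its translates under $N_{x,0+}$ span the image of $\phi$. The group $N_{x,0+}$ fixes $z$ and hence preserves $E_zW$.
\end{proof}

Let $V$ be a representation of $G$. By Lemma~\ref{lem:local}, $E_\tau V\subseteq E_\sigma V$ when $\sigma$ is a face of $\tau$. We therefore have a complex of oriented cellular chains $C_k(V)=\bigoplus_{\dim\sigma=k}E_\sigma V$, with an action of $G$ and an augmentation to $V$.

\begin{prop}\label{prop:res}
The complex $C_*(V)$ is a resolution of $V$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:exist}, applied to the homology of the augmented complex, it suffices to show that $E_xC_*(V)$ is a resolution of $E_xV$ for each $x$.

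Given a cell $\sigma$, choose an apartment containing $\sigma$ and $x$. Let $\sigma^*$ be the cell containing $y+\eps(x-y)$ for $y\in\sigma$. Let $n(\sigma)$ be the number of open half-apartments, bounded by walls, which contain $\sigma$ but not $x$. If $\sigma'$ is a face of $\sigma$, then $n(\sigma')\le n(\sigma)$, with equality exactly when $\sigma'^*=\sigma^*$. So $n$ defines a $U_x$-stable filtration of $C_*(V)$. The associated graded complex is the direct sum, over cells $\tau$ with $\tau=\tau^*$, of the complexes $\bigoplus_{\sigma^*=\tau}E_\sigma V$.

Consider the subcomplex $\bigoplus_\sigma E_{\sigma^*}V$ of the graded complex. An element of $U_x$ which stabilises a cell fixes it pointwise, since it preserves types. So the quotient is a sum of representations induced to $U_x$ from the $E_\sigma V/E_{\sigma^*}V$. By Frobenius reciprocity and Lemma~\ref{lem:local}\,\emph{ii)}, it is killed by $E_x$.

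The $\tau$-part of the subcomplex computes the Borel--Moore homology of the union $Y_\tau$ of the cells with $\sigma^*=\tau$, with constant coefficients $E_\tau V$. If $x\notin\tau$, the rays from $x$ exhibit $Y_\tau$ as the product of a space with a half-open interval, and this homology vanishes. If $x\in\tau$, then $Y_\tau$ is the closure of $\tau$, and the homology is $E_xV$ in degree zero.
\end{proof}

\subsection{Discrete series as unit vectors}
From now on we use the barycentric subdivision of the cells, whose open simplices are fixed pointwise by their stabilisers. Subdivision does not change homology, so Proposition~\ref{prop:res} holds for simplicial chains too. Let $\cS$ be a set of representatives for the finitely many $G$-orbits of simplices. Fix a Haar measure giving compact open subgroups rational volume.

Call $\rho\in\Irr(G_\sigma)$ polystable if its constituents on $U_\sigma$ are. Define a graph $\Gamma$ whose vertices are the pairs $(\sigma,\rho)$ with $\sigma\in\cS$ and $\rho$ polystable. For each $\tau\in\cS$, write each face of $\tau$ as $g\sigma$, with $\sigma\in\cS$ and $g$ chosen once and for all. Join $(\tau,\rho')$ to $(\sigma,\rho)$ if the multiplicity
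\begin{equation}\label{eq:mult}
 \langle\rho',{}^g\rho\rangle_{G_\tau}
\end{equation}
is non-zero for one of these faces.

\begin{lem}\label{lem:bounded}
The vertices of $\Gamma$ can be partitioned into classes of bounded size with the following properties. Each connected component lies in one class. For each irreducible $V$, the vertices $(\sigma,\rho)$ with $\rho$ occurring in $V$ lie in one class.
\end{lem}

\begin{proof}
Consider the equivalence relation generated by conjugacy and linkage on pairs $(x,\theta)$, with $\theta\in\Irr(U_x)$ polystable. It partitions the vertices. Adjacent vertices lie above equivalent pairs. Any two pairs occurring in an irreducible $V$ are equivalent, because the translates of one isotypic component span $V$.

Let $M$ be a support of $\theta$. By Propositions~\ref{prop:link} and~\ref{prop:cr}\,\emph{ii)}, a pair linked to $(x,\theta)$ is conjugate to
\[
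 (y,i_y(\theta_M))\quad\text{for some }y\in x+\fa_M.
\]
Each such pair again has support $M$, with the same $\theta_M$. So, up to conjugacy, these pairs exhaust the equivalence class. By conjugating, we can assume that $M$ contains a fixed torus $S$ and that $x$ lies in a fixed compact subset of $\cA(S)$. There are finitely many such $M$. Using the centre of $M$, we can then move $y$ into a fixed compact set. This set meets finitely many simplices. Each carries at most one character $i_y(\theta_M)$, and at most $|G_y:U_y|$ irreducible characters of $G_y$ lie above it.
\end{proof}

Let $\cR$ be the group of $G$-equivariant families $v=(v_\sigma)$, where $v_\sigma$ is a finite $\Z$-linear combination of polystable characters of $G_\sigma$, such that
\begin{equation}\label{eq:compat}
 v_\tau=E_\tau\Res^{G_\sigma}_{G_\tau}v_\sigma\qquad\text{whenever $\sigma$ is a face of $\tau$.}
\end{equation}
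By Lemma~\ref{lem:bounded} and admissibility, a representation $V$ of finite length gives an element $[V]=(E_\sigma V)$ of $\cR$. For $v,w\in\cR$ put
\[
 \EP(v,w)=\sum_{\sigma\in\cS}(-1)^{\dim\sigma}\langle v_\sigma,w_\sigma\rangle_{G_\sigma},\qquad
 f_v=\sum_{\sigma\in\cS}(-1)^{\dim\sigma}\frac{\overline{v_\sigma}}{\vol(G_\sigma)},
\]
where characters are extended by zero to $G$, and put $d(v)=f_v(1)$. Then $\tr V(f_v)=\EP(v,[V])$. Representations compactly induced from compact open subgroups are projective, so Proposition~\ref{prop:res} gives
\[
 \EP([V],[V'])=\sum_i(-1)^i\dim\Ext^i_G(V,V').
\]
We need three results from harmonic analysis.
\begin{itemize}
\item[(H1)] The last sum is the inner product of the characters of $V$ and $V'$ over the regular elliptic conjugacy classes. It vanishes if $V$ or $V'$ is induced from a proper parabolic subgroup, and the discrete series are orthonormal for it \cite[III.4]{SS}.
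\item[(H2)] A function in $C_c^\infty(G)$ with trace zero on all irreducible representations is killed by every invariant distribution \cite{Ka}.
\item[(H3)] For $f\in C_c^\infty(G)$, the value $f(1)$ is the integral of $\tr V(f)$ against the Plancherel measure. This measure gives mass $d(\pi)$ to each discrete series $\pi$. The rest of it is carried by irreducible representations induced from proper parabolic subgroups \cite{W2}.
\end{itemize}

The next proposition ensures that the equations \eqref{eq:compat} have no spurious solutions.

\begin{prop}\label{prop:span}
The elements $[V]$, with $V$ irreducible, span $\cR\otimes\Q$.
\end{prop}

\begin{proof}
We first attach to $v\in\cR$ an invariant distribution $\Theta_v$ on $G$ such that
\begin{equation}\label{eq:theta}
 \Theta_v\bigl(\bar\rho/\vol(G_\sigma)\bigr)=\langle\rho,v_\sigma\rangle\qquad\text{for all vertices $(\sigma,\rho)$ of $\Gamma$.}
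\end{equation}
Let $K$ be a compact open subgroup, fixing a point $x$, and let $\Sigma$ be a finite convex $K$-stable subcomplex of $\cB$. Arbitrarily large ones exist, for example the fixed sets of small open normal subgroups of $K$. Define a virtual character of $K$ by
\[
 v(\Sigma)=\sum_{\sigma\in K\backslash\Sigma}(-1)^{\dim\sigma}\Ind_{K\cap G_\sigma}^Kv_\sigma.
\]
The multiplicity of $\kappa\in\Irr(K)$ in $v(\Sigma)$ is the integral over $K\backslash\Sigma$ of $\varphi(y)=\langle\kappa,v_y\rangle_{K\cap G_y}$, with respect to the compactly supported Euler characteristic. We claim that it is independent of $\Sigma$ once $\Sigma$ is large.

Choose $R>0$ with $G_{x,R}\subseteq\ker\kappa$. Given $y$, write $y=x+\sum t_i\omega_i$ in an apartment, where $t_i\ge0$ and $(\omega_i)$ is the basis dual to a system of simple roots. Put
\[
 \pr(y)=x+\sum\min(t_i,R)\,\omega_i.
\]
Affine roots which are non-negative at $x$ and $y$ are non-negative at $\pr(y)$. By (B4), $\pr$ is therefore a well-defined $K$-equivariant retraction onto a compact polyhedron $\Sigma_0$. It is constant on each segment $[\pr(y),y]$.

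Let $y\notin\Sigma_0$, and put $\nu=\pr(y)-y$ and $z=y+\eps\nu$. A root $a$ with $a(\nu)>0$ has $a(x-y)>R$, so $N_\nu\cap G_{y,0}\subseteq\ker\kappa$. By Lemma~\ref{lem:local}\,\emph{i)}, every $(K\cap G_y)$-map from $\kappa$ to a polystable representation $W$ of $G_y$ has image in $E_zW$. Since $K\cap G_y=K\cap G_z$, equation \eqref{eq:compat} gives $\varphi(z)=\varphi(y)$.

Now let $\Sigma\supseteq\Sigma_0$. Map a point $y$ of $\Sigma\smallsetminus\Sigma_0$ to the germ of $[\pr(y),y]$ at $\pr(y)$. Modulo $K$, each fibre is a finite tree with its root removed. By the previous paragraph it is a disjoint union of half-open intervals on which $\varphi$ is constant. Such intervals have Euler characteristic zero. By Fubini's theorem for the semialgebraic Euler characteristic, the integral over $K\backslash\Sigma$ equals that over $K\backslash\Sigma_0$. This proves the claim.

Thus the $v(\Sigma)$ converge to a distribution on $K$. These distributions are compatible with restriction and conjugation. They glue to an invariant distribution on the union of all compact open subgroups, which is open and closed in $G$. Let $\Theta_v$ be its extension by zero. If $K=G_x$ and $\kappa$ is polystable, the same argument works with $\pr(y)=x$, by Lemma~\ref{lem:local}\,\emph{ii)}. The multiplicity is then $\varphi(x)$, which is \eqref{eq:theta}.

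The group $\cR$ is the direct sum of its parts supported on the classes of Lemma~\ref{lem:bounded}. Each part has finite rank, and each $[V]$ lies in one of them. It therefore suffices to show that a linear form $v\mapsto\sum a_{\sigma,\rho}\langle\rho,v_\sigma\rangle$, with finitely many terms, vanishes on $\cR$ if it vanishes on all $[V]$. In that case $f=\sum a_{\sigma,\rho}\bar\rho/\vol(G_\sigma)$ has trace zero on all irreducible representations. So $\Theta_v(f)=0$ by (H2), and \eqref{eq:theta} completes the proof.
\end{proof}

\begin{thm}\label{thm:unit}
The form $\EP$ is positive semidefinite on $\cR$, and $d$ vanishes on its radical $\cR^0$. The map $\pi\mapsto[\pi]$ is a bijection from the discrete series of $G$ onto
\[
 \{v\in\cR/\cR^0\mid \EP(v,v)=1,\ d(v)>0\},
\]
and $d([\pi])=d(\pi)$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:span} and (H1), the form is positive semidefinite, and $f_v$ has trace zero on properly induced representations. So (H3) gives
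\[
 d(v)=\sum_\pi d(\pi)\EP(v,[\pi]),
\]
summed over the discrete series. Hence $d$ vanishes on $\cR^0$. By orthonormality, $d([\pi])=d(\pi)$ and the map is injective. If $d(v)>0$, then the integer $\EP(v,[\pi])$ is positive for some $\pi$. If also $\EP(v,v)=1$, then $\EP(v-[\pi],v-[\pi])\le0$, so $v-[\pi]\in\cR^0$.
\end{proof}

\subsection{The partial zeta series}
Let $\fc$ be a connected component of $\Gamma$, and let $D(\fc)$ be the least degree of a character in $\fc$. The \emph{shape} of $\fc$ is the isomorphism class of its set of vertices, equipped with the labels $\sigma$, the ratios $\rho(1)/D(\fc)$ and all the multiplicities \eqref{eq:mult}. For a shape $\fh$, define the \emph{partial zeta series}
\[
 Z_\fh(s)=\sum_{\fc\text{ of shape }\fh}D(\fc)^{-s}.
\]
Its coefficients are finite. Indeed, the groups $G_\sigma$ have perfect Lie algebra, and so have finitely many irreducible characters of each degree.

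\begin{prop}\label{prop:partial}
There are finitely many shapes, and
\[
 Z_G(s)=\sum_\fh F_\fh(s)Z_\fh(s),
\]
where each $F_\fh(s)$ is a finite sum of terms $c^{-s}$ with $c\in\Q_{>0}$.
\end{prop}

\begin{proof}
Components have bounded size, by Lemma~\ref{lem:bounded}. The multiplicity \eqref{eq:mult} is at most $|G_{g\sigma}:G_\tau|$. If it is non-zero, the two characters lie above a common irreducible character of the core of $G_\tau$ in $G_{g\sigma}$. Their degrees are bounded integer multiples of its degree, so their ratio lies in a finite set. Hence there are finitely many shapes.

The equations \eqref{eq:compat} relate only adjacent vertices. So $\cR$ is the orthogonal sum of its parts $\cR_\fc$ supported on the components. A unit vector in an orthogonal sum of positive definite integral lattices lies in one summand. Finally, the shape of $\fc$ determines $\cR_\fc$, the form $\EP$ on it and the linear form $d/D(\fc)$. Now apply Theorem~\ref{thm:unit}.
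\end{proof}

\section{Rationality of the partial zeta series}\label{sec:rat}

\subsection{Bounded Brauer induction}

\begin{lem}\label{lem:brauer}
Let $K$ be a compact $p$-adic analytic group. There is a constant $B$ such that every $\rho\in\Irr(K)$ can be written as
\begin{equation}\label{eq:brauer}
 \rho=\sum_{i=1}^Bn_i\Ind_{H_i}^K\chi_i,
\end{equation}
with linear pairs $(H_i,\chi_i)$ and integers $|n_i|\le B$, where each $\Ind_{H_i}^K\chi_i$ has norm at most $B$ and $|K:H_i|\le B\,|K:H_j|$ for all $i,j$.
\end{lem}

\begin{proof}
Let $N$ be an open normal uniform subgroup, of dimension $d$. Write $\rho=\Ind_H^K\psi$ with $\psi$ primitive, and let $Q$ be the image of $H\cap N$ in $H/\ker\psi$. It is a $p$-group with at most $d$ generators. By primitivity, every characteristic abelian subgroup of $Q$ acts by scalars.

If $Q$ had class $c\ge3$, the term $\gamma_{c-1}(Q)$ of its lower central series would be abelian and non-central. So the class is at most two. If $Q/Z(Q)$ had exponent $p^k$ with $k\ge2$, the $p^{k-1}$-th powers would generate a non-central abelian subgroup. Hence $|Q:Z(Q)|\le p^d$.

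Let $Z$ be the preimage of $Z(Q)$ in $H\cap N$. It has bounded index in $H$, and acts in $\psi$ by a linear character $\zeta$. The commutator pairing on $Q/Z(Q)$ is non-degenerate, so $H\cap N$ has a unique irreducible character $\psi_0$ above $\zeta$.

By Brauer's theorem for $H/Z$, we have $1_H=\sum m_j\Ind_{A_j}^H\lambda_j$, where each $A_j/Z$ is nilpotent and $\lambda_j$ is a linear character of it. The number of terms and the $m_j$ are bounded, because $|H/Z|$ is. Multiply this identity by $\psi$. The constituents of $\lambda_j\psi|_{A_j}$ are boundedly many characters of the nilpotent group $A_j/\ker\zeta$. Each is therefore induced from a linear pair $(H_i,\chi_i)$ with $H_i\supseteq Z$ and $\chi_i|_Z=\zeta$. Inducing to $K$ gives \eqref{eq:brauer}, with the bounds on the coefficients and indices.

Finally, $\Ind_{H_i}^K\chi_i$ is contained in $\Ind_Z^K\zeta$, which is a bounded multiple of $\Ind_{H\cap N}^K\psi_0$. By Mackey's formula $\Ind_{H\cap N}^N\psi_0$ is contained in $\rho|_N$. As $\Ind_N^K(\rho|_N)$ has length at most $|K:N|^2$, the norms are bounded.
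\end{proof}

\begin{prop}\label{prop:definable}
For every compact $p$-adic analytic group $K$ there is a definable set $X_K$, with a surjection onto $\Irr(K)$, such that:
\begin{enumerate}
\item the prime-to-$p$ part of $\rho(1)$ takes finitely many values, and both it and the $p$-adic valuation of $\rho(1)$ are definable on $X_K$;
\item for every open embedding $K'\to K$, the bounded function $\langle\rho',\rho\rangle_{K'}$ is definable on $X_{K'}\times X_K$.
\end{enumerate}
\end{prop}

\begin{proof}
The inner product $\langle\Ind_H^K\chi,\Ind_{H'}^K\chi'\rangle$ is the number of double cosets $HgH'$ for which $\chi$ and ${}^g\chi'$ agree on $H\cap{}^gH'$. For each fixed $m$, the condition that this number equals $m$ is definable, by Lemma~\ref{lem:pairs}. So the expressions \eqref{eq:brauer} satisfying the bounds of Lemma~\ref{lem:brauer} are parametrised by a definable set. The inner product of two of them is definable, since it is a bounded combination of bounded numbers of double cosets. The degree of such an expression is $|K:H_1|$ times a definable factor with finitely many values.

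Let $X_K$ consist of the expressions of norm one and positive degree. Then \emph{i)} holds. For \emph{ii)}, write $\langle\rho',\rho\rangle_{K'}=\langle\Ind_{K'}^K\rho',\rho\rangle_K$, and note that induction from $K'$ to $K$ takes characters of bounded norm to characters of bounded norm.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:main}}
Fix a shape $\fh$, with vertices labelled $\sigma_1,\dots,\sigma_k$, and a positive integer $c$ prime to $p$. Let $X_n$ be the set of elements of $X_{G_{\sigma_1}}\times\dots\times X_{G_{\sigma_k}}$ whose characters $\rho_1,\dots,\rho_k$ enumerate a component $\fc$ of shape $\fh$ with $D(\fc)=cp^n$. We want this family to be definable, and so we first show that polystability is definable.

Fix $x\in\sigma$. For $\theta\in\Irr(U_x)$ and $s>0$, put
\[
 \Delta_s(\theta)=\{\nu\in T_x\mid\theta^{N_\nu\cap G_{x,s}}\ne0\}.
\]
By Lemma~\ref{lem:normal}, the constituents of $\theta|_{G_{x,s}}$ have a support if and only if $\Delta_s(\theta)$ contains two opposite vectors $\pm\nu$ with $C(\nu)$ a maximal face of $\Delta_s(\theta)$. Since $T_x$ has finitely many faces, this is a Boolean combination of conditions $\theta^{N\cap G_{x,s}}\ne0$, for finitely many fixed unipotent radicals $N$.

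As $U_x$ is pro-$p$, we have $\theta=\Ind_H^{U_x}\chi$ for a linear pair $(H,\chi)$. By Mackey's formula, $\theta^{N\cap G_{x,s}}\neq0$ if and only if $\chi$ is trivial on $H\cap{}^g(N_{x,s})$ for some $g\in U_x$. The jumps at $x$ lie in finitely many cosets of $\Z$. Along each coset the groups $N_{x,s}$ form a definable family: by (B2) they are products of subgroups of root groups, and these are given in algebraic coordinates by linear inequalities between $s$ and valuations of polynomials. Thus polystability of $\theta$ is a first order condition on $(H,\chi)$. A character $\rho\in\Irr(G_\sigma)$ is polystable if and only if it contains $\Ind_H^{U_x}\chi$ for some $(H,\chi)$ for which this induced character is irreducible and polystable. This is definable, by counting double cosets as in Proposition~\ref{prop:definable}.

By Proposition~\ref{prop:definable}, it is now a first order condition that the $(\sigma_i,\rho_i)$ are distinct vertices of $\Gamma$, with the prescribed multiplicities and degrees, and that every vertex adjacent to one of them is among them. Hence $(X_n)$ is a definable family. The relation of enumerating the same component is definable too, and it has finitely many classes on each $X_n$.

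By Theorem~\ref{thm:cluckers}, the part of $Z_\fh(s)$ coming from components with $D(\fc)\in cp^{\Z}$ is $c^{-s}$ times a rational function of $p^{-s}$. Only finitely many $c$ occur, so $Z_\fh(s)$ is virtually rational. Finally, rescale the Haar measure to clear the denominators in the $F_\fh(s)$. Theorem~\ref{thm:main} follows from Proposition~\ref{prop:partial}. \qed

\section{Special values and the abscissa}\label{sec:values}

\subsection{The sum of the squares of the degrees}
An irreducible representation has \emph{depth at most $e$} if it has non-zero $G_{x,e+}$-fixed vectors for some $x$. Normalise the valuation of $F$ to have image $\Z$. For an integer $e\ge0$, the group $G_{x,e+}$ depends only on the facet $\mathcal F$ of $x$, in the usual polysimplicial structure of $\cB$. Let $G_{\mathcal F}$ be the stabiliser of $\mathcal F$.

\begin{prop}\label{prop:squares}
With $\mathcal F$ running over the $G$-orbits of facets,
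\[
 \sum_{\operatorname{depth}(\pi)\le e}d(\pi)^2=\sum_{\mathcal F}\frac{(-1)^{\dim\mathcal F}}{\vol(G_{\mathcal F})\vol(G_{\mathcal F,e+})}.
\]
For fixed $x$, this equals $c\,|U_x:G_{x,e+}|$, with $c\in\Q_{>0}$ independent of $e$.
\end{prop}

\begin{proof}
The right-hand side is $f(1)$, where $f$ is the corresponding combination of the characteristic functions of the $G_{\mathcal F,e+}$. We have
\[
 \tr V(f)=\sum_{\mathcal F}(-1)^{\dim\mathcal F}\frac{\dim V^{G_{\mathcal F,e+}}}{\vol(G_{\mathcal F})}.
\]
Let $V$ be irreducible. If its depth exceeds $e$, the trace is zero. Otherwise the spaces $V^{G_{\mathcal F,e+}}$ give a projective resolution of $V$ \cite{SS,Vi,MS}, and $\tr V(f)$ is the value at $1$ of its Euler--Poincar\'e function. That function has the same traces as $f_{[V]}$, so $\tr V(f)=d([V])$ by (H3). This is $d(V)$ for a discrete series and zero for a properly induced representation. The formula now follows from (H3).

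The affine roots are periodic under integer shifts, so the ratio $\vol(G_{\mathcal F,e+})/\vol(G_{x,e+})$ is independent of $e$. The constant $c$ is positive because the Steinberg representation has depth zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cons}, i) and ii)]
We have $\zeta_G(s)=\sum n_i^{-s}f_i(p^{-s})$, where the $f_i$ are power series with non-negative integer coefficients and denominators as in Theorem~\ref{thm:cluckers}. There are infinitely many discrete series, by Proposition~\ref{prop:squares}. This gives \emph{i)}.

For \emph{ii)} we use the argument of \cite{GJK}. The $f_i$ converge $p$-adically on the open unit disc. So for $k\ge1$ they have no pole at $p^k$, and the rational number $\zeta_G(-k)$ is the $p$-adic sum of the $d(\pi)^k$. For $k=2$, the partial sums in Proposition~\ref{prop:squares} tend to zero in $\Q_p$.
\end{proof}

\subsection{The abscissa}
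Let $G$ be almost simple of absolute rank $\ell$, so that there are $\ell h$ absolute roots and $\dim G=\ell h+\ell$. Identify the Lie algebra $\fg$ with its Pontryagin dual, using the Killing form and an additive character of $F$.

We use the orbit method in the following form \cite{Ho,Ja}. Let $\Lambda$ be a lattice in $\fg$, multiplied by a sufficiently high power of $p$. To each $\vartheta\in\Irr(\exp\Lambda)$ corresponds an orbit of characters of $\Lambda$, and on $2\Lambda$ the function $\vartheta\circ\exp$ is a multiple of their sum. If $X\in\fg$ represents one of these characters, then
\begin{equation}\label{eq:orbit}
 \vartheta(1)^2\asymp\prod_i\max(1,|e_i|)\ \ge\ \delta(X):=\prod_\alpha\max(1,|\alpha(X)|).
\end{equation}
Here the $e_i$ are the elementary divisors of $\ad X$ relative to $\Lambda$, and the $\alpha(X)$ are its eigenvalues.

\begin{lem}\label{lem:cartan}
For every Cartan subalgebra $\ft$ of $\fg$ and every $s>2/h$, the integral $\int_\ft\delta(X)^{-s/2}dX$ converges.
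\end{lem}

\begin{proof}
A Coxeter element has $\ell$ orbits on the roots, each of size $h$, and these have linearly independent representatives \cite[VI.1.11]{Bo}. So the roots form a disjoint union of $h$ bases. By H\"older's inequality it suffices to integrate $\prod_i\max(1,|\beta_i(X)|)^{-sh/2}$ for a basis $\beta_1,\dots,\beta_\ell$. The lattice $\{X\in\ft\mid|\beta_i(X)|\le R_i\text{ for all }i\}$ has volume $O(R_1\cdots R_\ell)$, as one sees by estimating the determinant of a basis of it. Since $sh/2>1$, the integral converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cons}, iii)]
A discrete series $\pi$ of depth at most $e$ contains some $\vartheta\in\Irr(\exp\Lambda)$ for which $X$ has norm $O(q^e)$. As $\ad X$ has rank at most $\ell h$, we get $\vartheta(1)^2\ll q^{e\ell h}$. Applying (H3) to $\bar\vartheta$ gives $d(\pi)\ll\vartheta(1)$. By Proposition~\ref{prop:squares}, the squares of these formal degrees add up to $\gg q^{e(\ell h+\ell)}$. So there are $\gg q^{e\ell}$ discrete series of formal degree $\ll q^{e\ell h/2}$, and the abscissa is at least $2/h$.

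For the upper bound, call a test function on $G$ or $\fg$ \emph{cuspidal} if its regular non-elliptic orbital integrals vanish. Let $m$ be the measure on regular elliptic classes given by Weyl's integration formula. On a Cartan subalgebra its density is a constant times $\prod_\alpha|\alpha(X)|$, the product being over the roots; this is $O(\delta(X))$. Write $\|\phi\|$ for the $L^2(m)$-norm of the orbital integrals of $\phi$. By Waldspurger's local trace formula \cite{W1}, the Fourier transform on $\fg$ preserves cuspidal functions and their norms.

Fix $s>2/h$, let $D\ge1$, and put $A=\sum_{d(\pi)\le D}d(\pi)^2$. Represent each $[\pi]$, modulo $\cR^0$, by an element $v_\pi$ supported on one component of $\Gamma$, and put
\[
 f=\sum_{d(\pi)\le D}d(\pi)f_{v_\pi}.
\]
By (H2) and \cite[III.4]{SS}, $f_{v_\pi}$ is cuspidal, and its elliptic orbital integrals are the complex conjugates of the character values of $\pi$. Hence $f(1)=A=\|f\|^2$. By Proposition~\ref{prop:partial}, $f$ is a combination of characters $\rho$ of the groups $G_\sigma$, $\sigma\in\cS$, with $\rho(1)\ll D$.

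For a large fixed $R$, the union of the Moy--Prasad lattices $\fg_{y,R}$, $y\in\cB$, is invariant, open and closed \cite{AD}. The exponential identifies it with an invariant open and closed set $\mathcal U\subseteq G$. Finitely many of the groups $\exp\fg_{y,R}$ cover the compact sets $\mathcal U\cap G_\sigma$. By inclusion and exclusion, $f1_{\mathcal U}$ is a combination of restrictions $\rho|_H$. Here $H$ runs over a finite set of open subgroups, independent of $D$, each contained in some $\exp(2\Lambda)$ with $2\Lambda=\fg_{y,R}$.

Average each $\rho|_H$ under conjugation by $\exp\Lambda$. This changes neither its orbital integrals nor its value at $1$. The result is a multiple of $\Ind_H^{\exp\Lambda}(\rho|_H)$, which is supported on $\exp(2\Lambda)$ and has constituents of degree $\ll D$. Transporting the sum to $\fg$, we obtain a cuspidal function $\phi$ with $\phi(0)=A$ and $\|\phi\|\ll A^{1/2}$. By \eqref{eq:orbit}, $\hat\phi$ is supported in an invariant set $\Omega=\{X\mid\delta(X)\le CD^2\}$, with $C$ independent of $D$.

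There are finitely many classes of Cartan subalgebras, so Lemma~\ref{lem:cartan} gives $m(\Omega)\ll D^{2+s}$. By Weyl's formula and the Cauchy--Schwarz inequality,
\[
 A=\int_\fg\hat\phi\ \le\ \|\hat\phi\|\,m(\Omega)^{1/2}\ \ll\ A^{1/2}D^{1+s/2}.
\]
Thus $A\ll D^{2+s}$, and the number of discrete series with $D/2<d(\pi)\le D$ is $O(D^s)$. So the abscissa is at most $2/h$.
\end{proof}

\end{document}
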